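\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\pvar}{p\text{-var}}
\newcommand{\qvar}{q\text{-var}}
\newcommand{\hol}{1/p\text{-H\"ol}}

\begin{document}

\title[H\"ormander's Theorem for Gaussian Rough Paths]{H\"ormander's Theorem for Non-degenerate Gaussian Rough Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study equations $dY=V_0(Y)dt+V(Y)dX$ driven by a Gaussian rough path. Under H\"ormander's condition, $Y_T$ has a density as soon as the Wiener integrals of $X$ are non-degenerate. No zero-one law, scaling, roughness or independence of components is needed. The density is smooth if non-degeneracy holds at a polynomial rate, or more generally at rate $\exp((\log M)^{1+o(1)})$, and a counterexample shows that the exponent $1$ is sharp. The results apply to differentiable signals, to components of different regularity, and to covariances of finite $\rho$-variation in the whole range $\rho<2$.
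\end{abstract}

\maketitle

\section{Introduction}

H\"ormander's theorem gives a condition on Lie brackets under which a degenerate diffusion has a smooth density. Malliavin's proof \cite{Ma} works with the solution map on Wiener space, so one may ask which other Gaussian signals can take the place of Brownian motion. Rough path theory \cite{L98,FV} gives a meaning to
\begin{equation}\label{RDE}
dY=V_0(Y)\,dt+\sum_{i=1}^dV_i(Y)\,dX^i,\qquad Y_0=y_0\in\R^e,
\end{equation}
for a large class of continuous centered Gaussian processes $X$ on $[0,T]$ started at zero. Our vector fields are always in $C_b^\infty$, that is, bounded together with all their derivatives. We use H\"ormander's condition
\[
(\mathrm H):\quad \mathrm{Lie}[V_1,\dots,V_d]_{y_0}=\R^e
\]
and its weaker parabolic form
\[
(\mathrm P):\quad \mathrm{span}\big\{[V_{i_1},[\dots,[V_{i_k},V_j]]](y_0):k\ge0,\ 0\le i_l\le d,\ 1\le j\le d\big\}=\R^e .
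\]

The first result for general $X$ is due to Cass and Friz \cite{CF}. It followed work on the elliptic case \cite{CFV} and on fractional Brownian motion (fBm) with $H>1/2$ \cite{BH}. For $V_0=0$ and independent components, they deduce from (H) that a density exists, under four conditions: complementary Young regularity of the Cameron--Martin space, non-degeneracy, a zero-one law, and a scaled support condition at time zero. Friz and Shekhar \cite{FS} replaced the last of these by true roughness of the paths and allowed a drift.

Smoothness was obtained for fBm with $H>1/3$ by Hairer and Pillai \cite{HP}, using the Jacobian bounds of Cass, Litterer and Lyons \cite{CLL}. The most general result known to us is that of Cass, Hairer, Litterer and Tindel \cite{CHLT}; see also \cite{GOT}. It assumes IID components, complementary Young regularity, a non-determinism condition and a sign condition on conditional covariances, and it rests on a Norris lemma for H\"older rough signals.

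All these proofs pass from a vector field to its brackets by means of the irregularity or the small time scaling of $X$. We show that neither is needed. Suppose that $X$ lifts to a geometric $p$-rough path, and fix $1\le q\le p$ with $1/p+1/q>1$. With $\cH$ the Cameron--Martin space, put
\[
\cK=\cH\cap C^{\qvar},\qquad |h|_\cK=|h|_\cH+|h|_{\qvar},
\]
and for $f\in C^{\pvar}([0,T],\R^d)$ put
\[
\|f\|_*=\sup\Big\{\Big|\int_0^Tf\,dh\Big|:h\in\cK,\ |h|_\cK\le1\Big\}.
\]
Complementary Young regularity means that $\cK=\cH$. We do not assume it. When it holds, $\|f\|_*$ is comparable to the standard deviation of the Wiener integral $\int_0^Tf\,dX$. We state our results at time $T$; for an earlier time $t$, apply them on $[0,t]$.

\begin{theorem}\label{Main}
Assume that $X$ has a rough path lift as in Condition \ref{Lift}. Then $Y_T$ has a density with respect to Lebesgue measure in each of the following cases.
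\begin{enumerate}
\item[(i)] \textup{(H)} holds, and $\|f\|_*=0$ implies $f(0)=0$.
\item[(ii)] \textup{(P)} holds, and $\|f\|_*=0$ implies $f\equiv0$.
\end{enumerate}
\end{theorem}

The assumption on $X$ in (ii) is the non-degeneracy condition of \cite{CFV,CF}, for test functions of finite $p$-variation as used there. The weaker assumption in (i) is forced by the simplest equations. If it fails and $\cK=\cH$, then some equation $dY=f(t)\,dX$ is elliptic at time zero and has $Y_T=0$. For $p<2$ it is necessary and sufficient within a class of time-dependent equations (Remark \ref{Iff}).

Smoothness depends on a rate. Write $|f|_{\hol}$ for the sum of the supremum norm and the $1/p$-H\"older seminorm. Let $\psi(M)\in[1,\infty]$ be the least constant such that
\begin{equation}\label{Psi}
|f|_\infty\le M^{-1}|f|_{\hol}+\psi(M)\|f\|_*\qquad\text{for all }1/p\text{-H\"older }f,
\end{equation}
and consider the bound
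\[
(\mathrm Q_\beta):\quad \psi(M)\le\exp\big((\log M)^\beta\big)\quad\text{for all large }M .
\]
We say that $X$ is \emph{of Friz--Victoir type} if its components are independent and, for some $\rho\in[1,2)$, the 2D $\rho$-variation of their covariances on $[s,t]^2$ is at most $C(t-s)^{1/\rho}$. We then take $p\in(2\rho,4)$.

\begin{theorem}\label{Smooth}
Let $X$ be of Friz--Victoir type or, more generally, satisfy Conditions \ref{Lift} and \ref{Tail}. Assume \textup{(P)}, and assume that $(\mathrm Q_\beta)$ holds for every $\beta>1$, as it does when $\psi$ grows polynomially. Then $Y_T$ has a density in the Schwartz space.
\end{theorem}

It was suggested in \cite{FS} that a smoothness theory should exist for general non-degenerate Gaussian signals. Non-degeneracy alone is not enough, and the exponent in Theorem \ref{Smooth} cannot be raised.

\begin{theorem}\label{Sharp}
For every $\beta>1$ there is an equation \eqref{RDE} with the following properties. The vectors $V_1(y_0),\dots,V_d(y_0)$ span $\R^e$. The process $X$ satisfies Conditions \ref{Lift} and \ref{Tail}, the bound $(\mathrm Q_\beta)$, and all the hypotheses of \cite{CF}. The density of $Y_T$ is essentially unbounded on a compact set.
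\end{theorem}

In the following examples $X$ is of Friz--Victoir type. They are verified in Section \ref{Conditions}.

\begin{example}[Non-determinism]\label{ExCHLT}
The non-determinism and sign conditions of \cite{CHLT} imply that $\psi$ is polynomial, whatever the index of non-determinism. Theorem \ref{Smooth} therefore contains the main theorem of that paper, and dispenses with roughness and with complementary Young regularity.
\end{example}

\begin{example}[Smooth Cameron--Martin paths]\label{ExSmooth}
If $\cH$ contains every smooth path which is flat at time zero, then $\psi$ is polynomial. This covers independent fBm's with arbitrary Hurst parameters $H_1,\dots,H_d\in(1/4,1)$, and Brownian motion integrated any number of times. The property survives the addition of any independent process of Friz--Victoir type. The scaling condition of \cite{CF} fails when the $H_i$ differ, and differentiable signals satisfy neither that condition nor a roughness condition.
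\end{example}

\begin{example}[Stationary increments]\label{ExStat}
Let each component have stationary increments. If the support of each spectral measure has a finite accumulation point, Theorem \ref{Main} applies, even when the paths are analytic. If each spectral measure dominates $c(1+|\lambda|)^{-k}d\lambda$ for some $c,k>0$, as for Mat\'ern processes, Theorem \ref{Smooth} applies.
\end{example}

Some questions remain. We do not give a necessary and sufficient condition for autonomous equations, and we do not decide smoothness for analytic signals. When $\cK\ne\cH$, our hypotheses test non-degeneracy on $\cK$ only.

Our proofs obtain brackets by translating the signal. Let $F_W(s)$ be a coordinate of the pull-back of a vector field $W$ by the flow at time $s$. Its Cameron--Martin derivative is a Volterra operator, whose kernel has the diagonal values $F_{[V_i,W]}$. If these are not small, the operator has large rank, and $F_W$ is unlikely to be small. This replaces Norris' lemma \cite{No} in the usual induction over brackets. The same kernel underlies the Goh condition of control theory \cite{AS}. The principle that a Malliavin Hessian of large rank yields negative moments was used on Wiener chaoses by Herry, Malicet and Poly \cite{HMP}, and averaging over finitely many translations goes back to the stratification method \cite{DLS}. We also extend the tail estimate of \cite{CLL} to all $\rho<2$ without complementary Young regularity.

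\section{Preliminaries on RDEs and their Flows}

\subsection{Rough paths and translations}

We use standard facts from \cite[Chapters 6 and 9--12]{FV}. Young's inequality bounds $|\int f\,dh|$ by $C(|f|_\infty+|f|_{\pvar})|h|_{\qvar}$. The integral is continuous in each argument under uniform convergence with bounded variation norm. A geometric $p$-rough path $\bx$ has a translate $T_h\bx$ for each $h\in C^{\qvar}$, with $T_hT_k=T_{h+k}$ and
\begin{equation}\label{Transl}
\|T_h\bx\|_{\pvar;[s,t]}\le C\big(\|\bx\|_{\pvar;[s,t]}+|h|_{\qvar;[s,t]}\big).
\end{equation}
Here $\|\cdot\|$ is the homogeneous norm. We write $D_h$ for the derivative along $\lambda\mapsto T_{\lambda h}\bx$, and $u\cdot h=\sum_bu_bh_b$ for $u\in\R^n$ and paths $h_1,\dots,h_n$.

Put $\varpi(s,t)=\|\bx\|^p_{\pvar;[s,t]}+(t-s)$. Let $N(\bx)$ be the largest number of non-overlapping intervals on each of which $\|\bx\|_{\pvar}>1$. This is a variant of the greedy count of \cite{CLL}. The interval $[0,T]$ splits into at most $N(\bx)+1$ intervals on which $\|\bx\|^p_{\pvar}\le2$. Given a non-decreasing function $m$ with $m(\delta)\ge\delta^{1/p}$ and $m(0+)=0$, define
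\[
\Lambda(\bx)=2+\exp N(\bx)+\sup_{s<t}\frac{\varpi(s,t)^{1/p}}{m(t-s)} .
\]

\subsection{Pulled-back vector fields}

Let $\Phi_{s,t}$ be the flow of \eqref{RDE} driven by $\bx$, and $\Phi_t=\Phi_{0,t}$. For a vector field $W\in C_b^\infty$ put
\[
U_W(s)=\Phi_s^*W=(D\Phi_s)^{-1}\,W\circ\Phi_s,\qquad U_i=U_{V_i},\qquad A_h(s)=\sum_{i=1}^d\int_0^sU_i(r)\,dh^i_r .
\]
These are vector fields, and pull-back commutes with brackets. We write $|\cdot|_k$ for the $C_b^k$ norm, and $[V_I,W]=[V_{i_1},[\dots,[V_{i_l},W]]]$ for a word $I=(i_1,\dots,i_l)$.

\begin{lemma}\label{Flow}
Fix $W$ and integers $j,k\ge0$. There is $C$ such that the following hold for every $\bx$, with $\Lambda=\Lambda(\bx)$.
\begin{enumerate}
\item[(i)] The norms $|\Phi_s-\mathrm{id}|_k$, $|(D\Phi_s)^{-1}|_k$ and $|U_W(s)|_k$ are at most $\Lambda^C$, and $|U_W(t)-U_W(s)|_k\le\Lambda^C\varpi(s,t)^{1/p}$.
\item[(ii)] Evaluated at $T_{u\cdot h}\bx$, the maps $\Phi_T-\mathrm{id}\in C_b^k$ and $U_W\in C^{\pvar}([0,T],C_b^k)$ are smooth in $u$, and
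\begin{equation}\label{Deriv}
D_h\Phi_T=D\Phi_T\,A_h(T),\qquad D_hU_W(s)=[A_h(s),U_W(s)].
\end{equation}
At $T_h\bx$ with $|h|_{\qvar}\le1$, their derivatives $D_{h_1}\cdots D_{h_j}$ have norm at most $\Lambda^C\prod_l|h_l|_{\qvar}$.
\item[(iii)] Put $\nu=(\lfloor p\rfloor+1)/p>1$. If $\varpi(s,t)\le1$, then
\[
\Big|U_W(t)-U_W(s)-(t-s)U_{[V_0,W]}(s)-\sum_I\bx^I_{s,t}U_{[V_I,W]}(s)\Big|_0\le\Lambda^C\varpi(s,t)^\nu,
\]
where $I$ runs over the words in $\{1,\dots,d\}$ of length $1,\dots,\lfloor p\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
On an interval where $\varpi$ is bounded by a constant, the standard flow estimates give
\[
|\Phi_{s,t}-\mathrm{id}|_k+|(D\Phi_{s,t})^{-1}-I|_k\le C\varpi(s,t)^{1/p}.
\]
Composing $N(\bx)+1$ such maps gives bounds $C^{N(\bx)+1}$. Together with
\begin{equation}\label{Cocycle}
U_W(t)-U_W(s)=\Phi_s^*(\Phi_{s,t}^*W-W)
\end{equation}
this proves (i). By \eqref{Transl} the same partition serves for $T_h\bx$ when $|h|_{\qvar}\le1$. So at $T_h\bx$ the supremum norms in (i), and the $p$-variation of $U_W$, are also at most $\Lambda(\bx)^C$.

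For smooth paths the first identity in \eqref{Deriv} is the variation of constants formula, valid at every time $s$, and the second follows from it. Integrated along $\lambda\mapsto T_{\lambda h}\bx$, both pass to the limit under smooth approximation. By Young's inequality and $q\le p$, their right-hand sides are continuous multilinear expressions in $D\Phi_T$, $U_i$, $U_W$ and $h$ in the stated norms, with the loss of one space derivative. As $k$ is arbitrary, we may differentiate repeatedly. Each differentiation costs a factor $\Lambda^C|h_l|_{\qvar}$.

For (iii), apply the step-$\lfloor p\rfloor$ Euler estimate to $\Phi_{s,t}^*W$, with driving signal $(t,\bx)$ and the equation $dU_W=U_{[V_0,W]}dt+\sum_iU_{[V_i,W]}d\bx^i$; compare \cite{CF}. Iterated integrals of length at least two which contain $dt$ are $O(\varpi^{1+1/p})$ and join the remainder. Then use \eqref{Cocycle}.
\end{proof}

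\section{RDEs driven by Gaussian Signals}

We realize $X$ on its Wiener space and write $\xi(h)$ for the Gaussian variable attached to $h\in\cH$.

\begin{condition}\label{Lift}
$X$ lifts to a random geometric $p$-rough path $\bX$, and for each $h\in\cK$ we have $\bX(\omega+h)=T_h\bX(\omega)$ almost surely.
\end{condition}

This holds for the natural lift, the limit in probability of the lifts $S(X^D)$ of piecewise linear approximations. Indeed $S((X+h)^D)=T_{h^D}S(X^D)$, and we may pass to the limit by the Cameron--Martin theorem and continuity of translation. Under Condition \ref{Lift}, for $h\in\cK$ and bounded measurable $F$,
\begin{equation}\label{CM}
\EE F(\bX)=\EE\big[F(T_h\bX)\exp\big(-\xi(h)-\tfrac12|h|_\cH^2\big)\big].
\end{equation}

\begin{lemma}\label{Slices}
Let $h_1,\dots,h_n\in\cK$, let $\mathcal S$ be a Borel set of rough paths, and put $\mathcal S_\bx=\{u\in\R^n:T_{u\cdot h}\bx\in\mathcal S\}$.
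\begin{enumerate}
\item[(i)] If every $\mathcal S_\bx$ is Lebesgue-null, then $\PP(\bX\in\mathcal S)=0$.
\item[(ii)] Suppose $n\eta\max_b|h_b|_\cH\le1$, and every $\mathcal S_\bx\cap[-\eta,\eta]^n$ has diameter at most $\Delta$ in the maximum norm. Then $\PP(\bX\in\mathcal S)\le2(\Delta/\eta)^{n/2}$.
\item[(iii)] Let $\mathcal D\subset\cK$ be countable. If almost surely the vectors $D_hY_T$, $h\in\mathcal D$, span $\R^e$, then $Y_T$ has a density.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{CM} and Cauchy--Schwarz,
\[
\PP(\bX\in\mathcal S)^2\le\exp(|u\cdot h|_\cH^2)\,\PP(T_{u\cdot h}\bX\in\mathcal S).
\]
Averaging over $u$ in a cube gives (i) and (ii). For (iii), take $h_1,\dots,h_e\in\mathcal D$ and a Lebesgue-null Borel set $B$. By the inverse function theorem, (i) applies to $\{Y_T\in B,\ \det(D_{h_1}Y_T,\dots,D_{h_e}Y_T)\ne0\}$. There are countably many choices of $h_1,\dots,h_e$.
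\end{proof}

We can always choose $m$ so that $\Lambda(\bX)<\infty$ almost surely. Indeed, by uniform continuity of $\varpi$ there are $\delta_k\downarrow0$ with
\[
\PP\Big(\sup_{t-s\le\delta_k}\varpi(s,t)^{1/p}>2^{-k}\Big)\le2^{-k},
\]
and by Borel--Cantelli we may take $m(\delta)=\delta^{1/p}+2^{-k}$ on $(\delta_{k+1},\delta_k]$. For smoothness we need more.

\begin{condition}\label{Tail}
$\bX$ is $1/p$-H\"older and, for some $\kappa>0$ and all $n\ge1$,
\[
\PP\big(N(\bX)+\log(1+\|\bX\|_{\hol})>n\big)\le C\exp(-n^{1+\kappa}).
\]
\end{condition}

Under Condition \ref{Tail} we take $m(\delta)=\delta^{1/p}$, and obtain
\begin{equation}\label{LambdaTail}
\PP(\Lambda(\bX)>L)\le C\exp\big(-c(\log L)^{1+\kappa}\big).
\end{equation}
The next result is due to \cite{CLL} when $\cK=\cH$. As there, the proof uses Borell's inequality.

\begin{proposition}\label{FVtail}
If $X$ is of Friz--Victoir type, its natural lift satisfies Conditions \ref{Lift} and \ref{Tail}. In fact $\PP(N(\bX)>n)\le C\exp(-cn^{4/p})$.
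\end{proposition}

\begin{proof}
We recall from \cite[Chapter 15]{FV} that $\cH\hookrightarrow C^{\rho\text{-var}}$, that the lifts of the dyadic approximations $X^D$ converge to $\bX$ in $p$-variation in probability, and that their $1/p$-H\"older norms have Gaussian tails uniformly in $D$. The same holds for the pair $(X,X')$, where $X'$ is an independent copy of $X$. With $S_3$ the step-$3$ lift, there is therefore $K$, independent of $D$, such that
\[
E_D=\big\{\omega:\EE'\|S_3(\omega^D,X'^D)\|_{\hol}^6\le K\big\}
\]
has probability at least $1/2$.

Let $\omega\in E_D$, $r\ge1$ and $|k|_\cH\le r$. Put $x=\omega^D$ and $h=k^D$, and consider the control
\[
w(s,t)=|h|^\rho_{\rho\text{-var};[s,t]}+r^{p/2}(t-s),\qquad w(0,T)\le Cr^{p/2}.
\]
We estimate the iterated integrals of $x$ and $h$ of length $l\le3$ over an interval with $w=w(s,t)\le1$.

Those without $h$ are $O((t-s)^{l/p})$. One which contains $h$ exactly once is a linear functional $\ell(k)$, and
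\[
|\ell(k)|\le r\,(\EE'\ell(X')^2)^{1/2}\le Cr(t-s)^{l/p}.
\]
For $l=2,3$ this is $O(w^{l/p})$. Also $|h_{s,t}|\le w^{2/p}$, and $\int h\otimes dh=O(w^{4/p})$ by Young's inequality, since $\rho<2$.

It remains to treat an integral $\Xi$ of length three which contains $h$ at least twice. By Chen's identity and the bounds just obtained,
\[
\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}=O(w^{4/p}).
\]
The Riemann sums of $\Xi$ tend to zero, because the paths are Lipschitz. As $4/p>1$, the sewing lemma gives $\Xi_{s,t}=O(w^{4/p})$.

It follows that $\|S(x+h)\|^p_{\pvar;[s,t]}\le Cw(s,t)$ whenever $w(s,t)\le1$. Each interval counted by $N(S(x+h))$ thus has $w\ge c$, and $N(S(x+h))\le Cr^{p/2}$. Borell's inequality says that $E_D+\{|k|_\cH\le r\}$ has probability at least $1-\exp(-r^2/2)$. This proves the tail bound for $N(S(X^D))$, uniformly in $D$. Since $N$ is lower semicontinuous in $p$-variation, Fatou's lemma transfers it to $\bX$.
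\end{proof}

\section{Conditions on the Driving Process}\label{Conditions}

For $f:[0,T]\to\R^d$ put
\[
\|f\|_m=|f|_\infty+|f|_{\pvar}+\sup_{s<t}\frac{|f(t)-f(s)|}{m(t-s)}.
\]
The unit ball of this norm is convex and compact in the uniform topology, and $f\mapsto\int f\,dh$ is continuous on it for each $h\in\cK$.

\begin{condition}\label{NonDeg}
If $f\in C^{\pvar}$ and $\|f\|_*=0$, then $f\equiv0$.
\end{condition}

Under this condition there is a finite non-decreasing function $\psi$ with
\begin{equation}\label{Interp}
|f|_\infty\le M^{-1}\|f\|_m+\psi(M)\|f\|_* .
\end{equation}
Otherwise we could find $f_n$ with $\|f_n\|_m=1$, $|f_n|_\infty\ge1/M$ and $\|f_n\|_*\to0$, and a uniform limit point would contradict the condition. In the setting of Theorem \ref{Smooth}, \eqref{Interp} holds with the function $\psi$ of \eqref{Psi}, and we use that one. From here until the end of Section \ref{OnH}, statements involving $\psi$ assume \eqref{Interp}.

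\begin{lemma}\label{Probe}
For $r\in[0,T]$, $1\le i\le d$ and $M\ge1$ there is $h\in\cK$ with $|h|_\cK\le\psi(2M)$ and
\[
\Big|\int_0^Tf\,dh-f^i(r)\Big|\le M^{-1}\|f\|_m\qquad\text{for all }f.
\]
\end{lemma}

\begin{proof}
Let $f$ range over the unit ball of $\|\cdot\|_m$, and $h$ over the ball of radius $\psi(2M)$ in $\cK$. The function $f^i(r)-\int f\,dh$ is affine in each variable and continuous in the compact variable $f$. By the minimax theorem \cite{Fan} and \eqref{Interp},
\[
\inf_h\max_f\Big(f^i(r)-\int f\,dh\Big)=\max_f\big(f^i(r)-\psi(2M)\|f\|_*\big)\le\frac1{2M}.
\]
The set of $f$ is symmetric, so the claim follows.
\end{proof}

\begin{definition}
Choose a non-decreasing $\mu$ with $m(1/\mu(L))\le1/L$, and put $g(L)=\max(L^2,\psi(L),\mu(L))$. A quantity depending on $L\ge2$ is \emph{tame} if it is bounded by $g\circ\dots\circ g(L)$, with a number of factors independent of $L$.
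\end{definition}

Polynomials are tame, and so are sums, products and compositions of tame functions. Under the hypotheses of Theorem \ref{Smooth} we may take $\mu(L)=L^p$. Every tame $\Psi$ then satisfies
\begin{equation}\label{TameGrowth}
\log\Psi(L)\le(\log L)^{1+o(1)}.
\end{equation}

We now verify the examples. Suppose that for each coordinate, and each interval of length $\delta$ inside $(0,T)$, there is $h\in\cH$ in that coordinate which increases by $1$ across the interval, is constant on either side, and has $|h|_\cH\le C\delta^{-k}$. Integrating $f$ against such paths gives
\[
|f|_\infty\le C\delta^{1/p}|f|_{\hol}+C\delta^{-k}\|f\|_*,
\]
so $\psi$ is polynomial.

In Example \ref{ExCHLT}, consider one component, and let $\mathcal G$ be generated by its increments outside $[s,t]$. The conditions of \cite{CHLT} are
\[
v:=\mathrm{Var}(X_{s,t}\mid\mathcal G)\ge c(t-s)^\alpha,\qquad\mathrm{Cov}(X_{s',t'},X_{s,t}\mid\mathcal G)\ge0\quad\text{for }[s',t']\subset[s,t].
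\]
So $h=v^{-1}\mathrm{Cov}(X_\cdot,X_{s,t}\mid\mathcal G)$ is a path of the required kind, with $|h|_\cH=v^{-1/2}$.

In Example \ref{ExSmooth}, the closed graph theorem gives $|h|_\cH\le C|h|_{C^k}$ for some $k$ and all smooth $h$ flat at zero. We then use smooth steps.

In Example \ref{ExStat}, let $\Delta$ be the spectral measure of a component. For Hermitian $\phi\in L^2(\Delta)$, the path
\[
h_t=\int\frac{\exp(\mathrm i\lambda t)-1}{\mathrm i\lambda}\,\phi(\lambda)\,\Delta(d\lambda)
\]
lies in $\cH$. It is smooth if $\phi$ has compact support. So $\|f\|_*=0$ forces the entire function $\int_0^Tf(s)\exp(\mathrm i\lambda s)\,ds$ to vanish on the support of $\Delta$, which gives the first claim. Under the lower bound on $\Delta$, every path started at zero with derivative in $C_c^\infty(\R)$ has the above form, and Example \ref{ExSmooth} applies.

\section{A Norris Lemma without Roughness}

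For a unit vector $z\in\R^e$ put
\[
F^z_W(s)=\langle z,U_W(s)(y_0)\rangle .
\]
The following estimate is the main step towards Theorem \ref{Smooth}.

\begin{proposition}\label{Norris}
Let $W\in C_b^\infty$ and $1\le i\le d$. There is a tame $\Psi$ with the following property. For each $L\ge2$, outside a Borel set of probability at most $\exp(-L)$, we have for all unit vectors $z$
\[
\Lambda\le L\ \text{ and }\ |F^z_{[V_i,W]}|_\infty\ge1/L\quad\Longrightarrow\quad|F^z_W|_\infty\ge1/\Psi(L).
\]
\end{proposition}

\begin{proof}
Put $n=4\lceil L\rceil+8e+8$. All the parameters chosen below are deterministic.

\underline{Step 1: the kernel.} By \eqref{Deriv},
\[
D_hF^z_W(s)=\sum_{l=1}^d\int_0^sK_l(r,s)\,dh^l_r,\qquad K_l(r,s)=\langle z,[U_l(r),U_W(s)](y_0)\rangle,
\]
and $K_i(s,s)=F^z_{[V_i,W]}(s)$. Suppose $\Lambda\le L$. By Lemma \ref{Flow}, $|K_l|\le L^C$, and the increments of $K_l$ in either variable are at most $L^C\varpi^{1/p}$. We can therefore divide $[0,T]$ into equal intervals $J$ of length $\delta$, with $1/\delta$ tame, so that $K_i$ oscillates by at most $1/(20nL)$ on each $J\times J$.

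Fix $J$ and divide it into $2n$ equal consecutive intervals $J_1^-,J_1^+,\dots,J_n^-,J_n^+$. Let $r_a$ be the common endpoint of $J_a^-$ and $J_a^+$. Put
\[
\chi_a=\frac{2n}\delta\big(1_{J_a^+}-1_{J_a^-}\big),\qquad f_a^l(r)=\int_r^TK_l(r,s)\chi_a(s)\,ds .
\]
Then $\int\chi_a(s)\,D_hF^z_W(s)\,ds=\int f_a\,dh$ and $\|f_a\|_m\le L^Cn/\delta$. Lemma \ref{Probe} gives $h_1,\dots,h_n\in\cK$, of tame norm and independent of $\bx$ and $z$, such that
\[
\Big|\int f_a\,dh_b-f_a^i(r_b)\Big|\le\frac1{20nL}.
\]

\underline{Step 2: large rank.} For $\varepsilon>0$ let $\mathcal S(z,J)$ be the set of $\bx$ with
\[
\Lambda\le L,\qquad\sup_J|F^z_{[V_i,W]}|\ge\frac1{2L},\qquad|F^z_W|_\infty\le2\varepsilon .
\]
Let $\bx\in\mathcal S(z,J)$, and let $\kappa$ be a value of $F^z_{[V_i,W]}$ on $J$ with $|\kappa|\ge1/(2L)$. The number $f_a^i(r_b)$ is zero if $b>a$. It is an average of $K_i$ over points of $J\times J$ if $b=a$, and a difference of two such averages if $b<a$. Hence
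\[
\Big|\int f_a\,dh_b-\kappa1_{a=b}\Big|\le\frac1{10nL}\le\frac{|\kappa|}{5n}.
\]
Since $\int|\chi_a|=2$, we obtain $|D_{u\cdot h}F^z_W|_\infty\ge|u|_\infty/(8L)$ for all $u\in\R^n$.

Let $R=n\max_b|h_b|_\cK$. By Lemma \ref{Flow}(ii), the remainder in the first order Taylor expansion in $u$ is at most $L^CR^2|u|_\infty^2$ when $R|u|_\infty\le1$. So there is $\eta$, with $1/\eta$ tame and $2\eta R\le1$, such that
\[
|F^z_W(T_{u\cdot h}\bx)-F^z_W(\bx)|_\infty\ge\frac{|u|_\infty}{16L}\qquad\text{for }|u|_\infty\le2\eta .
\]
If $T_{u\cdot h}\bx$ also lies in $\mathcal S(z,J)$, then $|u|_\infty\le64L\varepsilon$. Lemma \ref{Slices}(ii) thus applies with $\Delta=64L\varepsilon$. For $\varepsilon\le(\eta/64L)^2$ it gives
\[
\PP(\bX\in\mathcal S(z,J))\le2\varepsilon^{n/4}.
\]

\underline{Step 3: uniformity in $z$.} On $\{\Lambda\le L\}$ the functions $F^z_W$ and $F^z_{[V_i,W]}$ are $L^C$-Lipschitz in $z$. Take $\varepsilon$ smaller still, with $1/\varepsilon$ tame, so that $\varepsilon\le\min(L^{-C},1/(2L),\delta/T)$. Choose an $\varepsilon^2$-net of the unit sphere with at most $C\varepsilon^{-2e}$ points. If the implication fails with $\Psi=1/\varepsilon$, then $\bx\in\mathcal S(z,J)$ for some $J$ and some $z$ in the net. The union of these sets has probability at most
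\[
C\varepsilon^{n/4-2e-1}\le C\varepsilon^{L+1}.
\]
This is at most $\exp(-L)$ once $\varepsilon$ is below a fixed constant.
\end{proof}

The drift is handled by a deterministic argument.

\begin{lemma}\label{Drift}
Let $W\in C_b^\infty$. There is a tame $\Psi$ such that, if $\Lambda\le L$ and $|F^z_{[V_0,W]}|_\infty\ge1/L$, then $|F^z_{W'}|_\infty\ge1/\Psi(L)$ for $W'=W$ or for some $W'=[V_I,W]$ with $I$ as in Lemma \ref{Flow}(iii).
\end{lemma}

\begin{proof}
There is an interval of length $\delta$, with $1/\delta$ tame, on which $|F^z_{[V_0,W]}|\ge1/(2L)$. Divide it into $k$ equal parts. By superadditivity, one part $[s,t]$ has $\varpi(s,t)\le L^C/k$. If $k\ge L^C$, Lemma \ref{Flow}(iii) gives
\[
\frac{\delta}{2Lk}\le C\max_{W'}|F^z_{W'}|_\infty+L^{C'}k^{-\nu}.
\]
Since $\nu>1$, a tame $k$ makes the last term at most half of the left-hand side.
\end{proof}

\section{On H\"ormander's Condition}\label{OnH}

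We first use (P) to obtain a quantitative submersion property.

\begin{proposition}\label{Submersion}
Assume \textup{(P)}. There is a tame $\Psi$ with the following property. For all large $L$ there are $h_1,\dots,h_n$ in the unit ball of $\cK$, with $n\le\Psi(L)$, and a Borel set $\mathcal G_L\subset\{\Lambda\le L\}$, such that
\[
\PP(\bX\notin\mathcal G_L)\le\PP(\Lambda(\bX)>L)+C\exp(-L)
\]
and, on $\mathcal G_L$,
\[
\max_b|\langle v,D_{h_b}Y_T\rangle|\ge1/\Psi(L)\qquad\text{for all unit }v\in\R^e .
\]
\end{proposition}

\begin{proof}
Give a bracket $W=[V_{i_1},[\dots,[V_{i_k},V_j]]]$ as in (P) a weight, by counting $1$ for each $i_l\ne0$ and $\lfloor p\rfloor+1$ for each $i_l=0$. We claim that there is a tame $\Psi_W$ such that, outside a set of probability at most $C\exp(-L)$, for all $z$,
\[
\Lambda\le L\ \text{ and }\ |F^z_W|_\infty\ge1/L\quad\Longrightarrow\quad\max_{1\le j\le d}|F^z_{V_j}|_\infty\ge1/\Psi_W(L).
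\]
This is trivial for weight zero. Otherwise apply Proposition \ref{Norris} if $i_1\ne0$, and Lemma \ref{Drift} if $i_1=0$. Either one gives $|F^z_{W'}|_\infty\ge1/L'$ for one of finitely many brackets $W'$ of smaller weight, with $L'\ge L$ tame. The claim follows by induction, applied at level $L'$.

Now $F^z_W(0)=\langle z,W(y_0)\rangle$. By (P) there are finitely many brackets $W$ with $\max_W|F^z_W(0)|\ge c>0$ for all $z$. Let $L\ge1/c$, and let $\mathcal G_L$ be $\{\Lambda\le L\}$ with the exceptional sets of these brackets removed. On $\mathcal G_L$ the function $f^z=(F^z_{V_1},\dots,F^z_{V_d})$ satisfies $\|f^z\|_m\le L^C$, and one of its coordinates has supremum norm at least $1/\Psi_1(L)$, with $\Psi_1$ tame. That coordinate has modulus at least $1/(2\Psi_1(L))$ at some point of a fixed grid of tame cardinality.

Apply Lemma \ref{Probe} at each grid point and for each coordinate, with $M=4L^C\Psi_1(L)$. One of the resulting paths $h$ has $|\int f^z\,dh|\ge1/(4\Psi_1(L))$. Finally, with $\tilde v=D\Phi_T(y_0)^{\top}v$ and $z=\tilde v/|\tilde v|$, \eqref{Deriv} gives
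\[
\langle v,D_hY_T\rangle=|\tilde v|\int_0^Tf^z\,dh,\qquad|\tilde v|\ge L^{-C}.
\]
Dividing the paths by a tame bound for their norms completes the proof.
\end{proof}

For Theorem \ref{Main}(i) we need a consequence of (H), taken from the usual proof of Chow's theorem. For a set $B$ of indices write $\partial_B=\prod_{j\in B}\partial/\partial u_j$.

\begin{lemma}\label{Chow}
Assume \textup{(H)} and let $\Phi$ be a diffeomorphism of $\R^e$. There are $i_1,\dots,i_n\in\{1,\dots,d\}$, distinct $a_1,\dots,a_e\in\{1,\dots,n\}$, and a set $B\subset\{1,\dots,n\}$ containing no $a_j$, such that
\[
E(u)=\Phi\circ\exp(u_nV_{i_n})\circ\dots\circ\exp(u_1V_{i_1})(y_0)
\]
satisfies $\partial_B\det(\partial_{a_1}E,\dots,\partial_{a_e}E)(0)\ne0$.
\end{lemma}

\begin{proof}
Choose iterated brackets $W_1,\dots,W_e$ of $V_1,\dots,V_d$, of lengths $k_1,\dots,k_e$, which form a basis at $y_0$. The iterated commutator of flows corresponding to $W_j$ has the form
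\[
C_j(t^j)(y)=y+t^j_1\cdots t^j_{k_j}R_j(t^j,y),
\]
with $R_j$ smooth and $R_j(0,\cdot)=\pm W_j$. For $G(t)=\Phi\circ C_e(t^e)\circ\dots\circ C_1(t^1)(y_0)$ it follows that
\[
\det\Big(\frac{\partial G}{\partial t^1_1},\dots,\frac{\partial G}{\partial t^e_1}\Big)=\big(c+O(|t|)\big)\prod_{j}\prod_{l\ge2}t^j_l,\qquad c\ne0 .
\]
This function is not flat at $0$. Now $G$ is the composition of a map of the form $E$ with a linear map. By the Cauchy--Binet formula, some $e\times e$ minor of $DE$ has a non-zero derivative at $0$. Finally, split each factor $\exp(u_jV_{i_j})$ into several factors with separate parameters. The differentiations, including those which define the minor, can then be taken in distinct variables.
\end{proof}

\section{Proof of the Main Results}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{Main}]
In case (ii), choose $m$ with $\Lambda(\bX)<\infty$ almost surely. Proposition \ref{Submersion} gives $\PP(\bX\in\mathcal G_L)\to1$. We apply Lemma \ref{Slices}(iii) to the directions obtained for all large integers $L$.

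Consider case (i). Fix any rough path $\bx$, put $\Phi=\Phi_T$, and take the data of Lemma \ref{Chow}. For $S=\{j_1<\dots<j_k\}$ let $V_S$ be the differential operator $V_{i_{j_1}}\cdots V_{i_{j_k}}$, so that $\partial_SE(0)=V_S\Phi(y_0)$. Given paths $h_j$, put $D_S=\prod_{j\in S}D_{h_j}$.

\underline{Step 1.} We find $h_1,\dots,h_n\in\cK$ with
\begin{equation}\label{Match}
D_S\Phi(y_0)=V_S\Phi(y_0)\qquad\text{for all }S\subset\{1,\dots,n\}.
\end{equation}
Suppose that $h_{j+1},\dots,h_n$ have been chosen. Let $P\subset\{1,\dots,j-1\}$ and $Q\subset\{j+1,\dots,n\}$. By Lemma \ref{Flow}(ii),
\[
V_PD_hD_Q\Phi(y_0)=\sum_{l=1}^d\int_0^Tf^l(r)\,dh^l_r,\qquad f^l(r)=V_PD_Q\big(D\Phi\,U_l(r)\big)(y_0),
\]
and $f$ has finite $p$-variation. Since $U_l(0)=V_l$ does not depend on the signal, $f^l(0)=V_PV_lD_Q\Phi(y_0)$.

As $P$, $Q$ and the coordinate of $\R^e$ vary, we obtain finitely many $\R^d$-valued functions $f$. By hypothesis, any linear combination of them which annihilates $\cK$ vanishes at time zero. By linear algebra there is thus $h_j\in\cK$ with $\int f\,dh_j=f^{i_j}(0)$ for all of them. This means that
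\[
V_PD_{h_j}D_Q\Phi(y_0)=V_PV_{i_j}D_Q\Phi(y_0).
\]
Applying these identities to the elements of $S$ in increasing order gives \eqref{Match}.

\underline{Step 2.} Put $\Delta=\det(D_{h_{a_1}}Y_T,\dots,D_{h_{a_e}}Y_T)$. By the Leibniz rule, $D_B\Delta$ involves only derivatives $D_SY_T$ in which no index is repeated. So \eqref{Match} and Lemma \ref{Chow} give $D_B\Delta(\bx)\ne0$.

Let $\mathcal D\subset\cK$ be a countable set which is uniformly dense in each ball of $\cK$ of integer radius. As a function of any one of the paths $h_j$ on which it depends, $D_B\Delta(\bx)$ has the form $\int f\,dh_j$ with $f\in C^{\pvar}$. We can therefore move these paths into $\mathcal D$ one at a time, keeping $D_B\Delta(\bx)\ne0$.

\underline{Step 3.} Fix a list of paths in $\mathcal D$, together with $a_1,\dots,a_e$ and $B$. The points at which a smooth function on $\R^n$ vanishes to finite order lie in countably many hypersurfaces. By Lemma \ref{Slices}(i), the event $\{\Delta=0,\ D_B\Delta\ne0\}$ is null. There are countably many such events, and by Step 2 every $\bx$ has $D_B\Delta(\bx)\neq0$ for some choice. Hence almost surely one of the determinants $\Delta$ is non-zero, and Lemma \ref{Slices}(iii) applies.
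\end{proof}

\begin{remark}\label{Iff}
Let $p<2$ and $q=p$, so that $\cK=\cH$. Consider $dY=\sum_iV_i(z_t,Y)\,dX^i$, where $V_i\in C_b^\infty$, $z$ is a deterministic path of finite $p$-variation, and the $V_i(z_0,\cdot)$ satisfy (H). Append $z$ to the signal and to the state. Lemma \ref{Flow} applies to the enlarged equation, and the proof of (i) goes through on the fibre over $z_0$. Conversely, if $\|f\|_*=0$ and $f(0)\ne0$, then $z=f$ and $V_i(z,y)=z^i$, cut off for large $z$, give $Y_T=y_0$. So \emph{all equations in this class have a density at time $T$ if and only if $\|f\|_*=0$ implies $f(0)=0$.}
\end{remark}

\subsection{Smoothness}

\begin{proof}[Proof of Theorem \ref{Smooth}]
By Proposition \ref{FVtail} we may assume Conditions \ref{Lift} and \ref{Tail}. Fix a large $L$ and the data of Proposition \ref{Submersion}. For a unit vector $v$ put $\phi(u)=\langle v,Y_T(T_{u\cdot h}\bX)\rangle$. By Lemma \ref{Flow}(ii) there is $\eta\le1/n$, with $1/\eta$ tame, for which the following holds. If $\bX\in\mathcal G_L$, then for some index $b$, throughout $[-\eta,\eta]^n$,
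\[
|\partial_b\phi|\ge\frac1{2\Psi(L)},\qquad|\partial_b^j\phi|\le L^{C_j}\quad(j\ge1).
\]
Let $\vartheta$ be a smooth probability density supported in $[-1,1]$, and put
\[
\mathcal E(u)=\exp\Big(-\sum_au_a\xi(h_a)-\tfrac12|u\cdot h|_\cH^2\Big).
\]
Averaging \eqref{CM} over $u$ gives
\[
\EE\exp(\mathrm i\lambda\langle v,Y_T\rangle)=\EE\int\exp(\mathrm i\lambda\phi(u))\,\mathcal E(u)\prod_{a=1}^n\eta^{-1}\vartheta(u_a/\eta)\,du .
\]
Since $\EE\,\mathcal E(u)^2\le4$ on the cube, the event $\bX\notin\mathcal G_L$ contributes at most $2\PP(\bX\notin\mathcal G_L)^{1/2}$.

On $\mathcal G_L$ we integrate by parts $k$ times in the single variable $u_b$. We have $|\partial_b^j\mathcal E|\le C_j(1+|\xi(h_b)|)^j\mathcal E$, and the right-hand side has expectation bounded uniformly on the cube. Summing over the $n$ possible values of $b$, we find a tame $\Psi_k$ with
\[
|\EE\exp(\mathrm i\lambda\langle v,Y_T\rangle)|\le2\big(\PP(\Lambda(\bX)>L)+C\exp(-L)\big)^{1/2}+\Psi_k(L)\lambda^{-k}
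\]
for all $\lambda>0$ and all unit $v$.

Choose $L$ by $(\log L)^{1+\kappa/2}=\log\lambda$. By \eqref{LambdaTail} the first term decays faster than any power of $\lambda$. By \eqref{TameGrowth} the second is at most $\lambda^{-k+o(1)}$. So the characteristic function of $Y_T$ decays faster than any power. Its derivatives are bounded, since $|Y_T-y_0|\le C(N(\bX)+1)$ has all moments. By interpolation on unit balls they also decay faster than any power. The characteristic function is thus a Schwartz function, and so is the density.
\end{proof}

\subsection{Sharpness}

The example works in three stages. The solution first records a Wiener integral $\zeta$. It then contracts the record by a random factor, whose logarithm has an almost exponential tail. Finally it subtracts a very accurate second reading of $\zeta$. Heavy tails of rough line integrals were studied for fBm in \cite{BG}.

\begin{proof}[Proof of Theorem \ref{Sharp}]
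Choose $\alpha\in(1/2,1)$, $\gamma>1$ and $\beta_0$ with $2\alpha\gamma<\beta_0<\beta$. Put $T=6$ and
\[
\sigma(r)=\exp\big(-(\log1/r)^{\beta_0}\big),\qquad0<r\le1 .
\]
Let $\varphi_0$ be smooth, with values in $[0,1]$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

\underline{Step 1: the signal.} Let $X=(B^1,B^2,Z^1,Z^2,G^1,G^2)$ have independent components. The $B^j$ are Brownian motions. With further independent Brownian motions $B^3,B^4$ and standard normal variables $\xi_k,\xi_k'$, put
\[
Z^1=B^3+\sum_{k\ge1}2^{-\alpha k}\xi_ks_k,\qquad Z^2=B^4+\sum_{k\ge1}2^{-\alpha k}\xi_k'c_k,
\]
where $s_k(t)=\sin(2\pi2^kt)$ and $c_k(t)=1-\cos(2\pi2^kt)$ on $[3,4]$, and both vanish elsewhere. Each $G^j$ is a copy of the process $G$ defined from a Brownian motion $B$ by
\[
G=B\ \text{ on }[0,5],\qquad dG=\zeta\,dt+\sigma(t-5)\,dB\ \text{ on }[5,6],\qquad\zeta=\int_0^6\varphi_0\,dB .
\]

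Fix $\alpha'\in(1/2,\alpha)$, $q=1/\alpha'$, and $p\in(2,3)$ with $1/p+1/q>1$. We have $X=M+R$, where $M$ is a martingale of Friz--Victoir type with $\rho=1$, and $R$ is a Gaussian process with $\alpha'$-H\"older paths. So $\cK=\cH$, and the natural lift is $\bX=T_R\mathbf M$. By \eqref{Transl},
\[
N(\bX)\le C\big(1+N(\mathbf M)+|R|_{\qvar}^q\big).
\]
Proposition \ref{FVtail}, Fernique's theorem and $q<2$ now give Condition \ref{Tail}. Since $X$ is a Brownian motion on $[0,3]$, it satisfies the zero-one law and the scaling condition of \cite{CF}.

To bound $\psi$ we need only consider $G$, since the Cameron--Martin spaces of the other components contain that of Brownian motion. Given $r$ and a small $\delta$, take an interval $J\subset[0,6]$ of length $\delta$, within distance $3\delta$ of $r$ and disjoint from $(5,5+\delta)$. Put $c_J=\delta^{-1}\int_J\varphi_0$. The path $h$ with
\[
\dot h=\delta^{-1}1_J+c_J1_{(5,5+\delta)}
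\]
is the shift of $G$ produced by shifting $\dot B$ by $\delta^{-1}1_J$ on $[0,5]$, by $0$ on $(5,5+\delta)$, and by $(\delta^{-1}1_J-c_J)/\sigma(t-5)$ afterwards. So $|h|_\cK\le C\delta^{-1/2}/\sigma(\delta)$. For continuous $f$ we have $\int f\,dh\to f(r)$ as $\delta\to0$, with error at most $C\delta^{1/p}|f|_{\hol}$. This proves Condition \ref{NonDeg}, and $\log\psi(M)\le C(\log M)^{\beta_0}$, hence $(\mathrm Q_\beta)$.

\underline{Step 2: the equation.} The state is $(\tau,\theta,a,y^1,y^2)\in\R^5$, started at zero. The first coordinate is a clock,
\[
d\tau=dt+\varphi(\tau)\,dB^1,\qquad\varphi\in C_c^\infty((-1,1)),\quad\varphi(0)=1 .
\]
By the support theorem, the event $E=\{\sup_t|\tau_t-t|\le1/10\}$ has positive probability. On $E$, the difference $\tau_t-t$ is constant for $t\ge6/5$. A finite measure on $\R$ has positive lower Lebesgue density at almost every point with respect to itself. So there is $o_0\in[-1/10,1/10]$ such that $o=\tau_6-6-o_0$ satisfies
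\begin{equation}\label{Clock}
\PP(E,\ |o|\le\varepsilon)\ge c\varepsilon\qquad\text{for all small }\varepsilon .
\end{equation}
We choose the following smooth functions:
\begin{itemize}
\item $\varphi_1\ge0$, non-zero and supported in $[13/4,15/4]$;
\item $A\in C_b^\infty(\R)$ with $A(y)=-y$ on $[-1,1]$;
\item $\chi\in C_c^\infty((1,2))$ with $\int\chi=1$;
\item $w$, supported in $[0,1/4]$, with $w(\theta)=\exp(-(\log1/\theta)^\gamma)$ on $(0,1/8]$.
\end{itemize}
As $\gamma>1$, $w$ is flat at $0$. Hence
\[
\varphi_2(s,\theta)=-w(\theta)\,\theta^{-1}\chi((s-5)/\theta),
\]
extended by zero to $\theta\le0$, lies in $C_b^\infty(\R^2)$. With $\hat\tau=\tau-o_0$, the remaining equations are
\begin{align*}
d\theta&=\varphi_0(\hat\tau)\,dB^2,\qquad da=dZ^1,\\
dy^j&=\big(\varphi_0(\hat\tau)+\varphi_2(\hat\tau,\theta)\big)\,dG^j+\varphi_1(\hat\tau)\sin(a)A(y^j)\,dZ^2 .
\end{align*}
The system is autonomous, has $C_b^\infty$ coefficients and is elliptic at the origin. By Theorem \ref{Main} it has a density at time $T$.

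On $E$ we may replace $\hat\tau_t$ by $t+o$ in the coefficients, and $\varphi_0,\varphi_1,\varphi_2$ act during successive periods. Therefore
\begin{equation}\label{Solved}
y^j_T=\exp(\mathcal NA)\Big(\int\varphi_0(t+o)\,dG^j\Big)+\int\varphi_2(t+o,\theta_T)\,dG^j,
\end{equation}
where $\exp(\mathcal NA)$ is the flow of $A$ at time
\[
\mathcal N=\int\varphi_1(t+o)\sin(Z^1_t)\,dZ^2_t .
\]
Each integrand is independent of its integrator, so these are conditionally Wiener integrals.

\underline{Step 3: strong contraction.} Let $F_k$ be the event that
\[
1\le2^{-\alpha k}\xi_k\le3/2\qquad\text{and}\qquad|Z^1-2^{-\alpha k}\xi_ks_k|_\infty\le1/10 .
\]
By Anderson's inequality, the second event has probability at least $\PP(|Z^1|_\infty\le1/10)>0$. So $\PP(F_k)\ge\exp(-C2^{2\alpha k})$.

On $F_k$ we have $|a_T|\le1$ and $\sin(Z^1)s_k\ge\frac2\pi s_k^2-\frac1{10}$. Since $1/\pi>1/10$, the coefficient of $\xi_k'$ in $\mathcal N$ is then at least $c_02^{(1-\alpha)k}$ for large $k$, uniformly in $o$. Given $B^1$ and $Z^1$, the rest of $\mathcal N$ is symmetric and independent of $\xi_k'$. Requiring $\xi_k'\ge2^{\alpha k}$, we obtain with $n_k=c_02^k$
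\begin{equation}\label{Contract}
\PP(\mathcal N\ge n_k,\ |a_T|\le1\mid B^1)\ge\exp(-C2^{2\alpha k})\qquad\text{on }E .
\end{equation}

\underline{Step 4: cancellation.} Put $\theta_k=\exp(-n_k^{1/\gamma})$ and $\varepsilon_k=\sigma(4\theta_k)$, so that $\varepsilon_k\le\theta_k$ for large $k$. If $\mathcal N\ge n_k$, there is $\theta^*\in(0,\theta_k]$ with $w(\theta^*)=\exp(-\mathcal N)$. Given $B^1,Z^1,Z^2$, the variable $\theta_T$ is centered Gaussian with variance between $1$ and $4$. With conditional probability at least $c\varepsilon_k$ it lies in $[\theta^*,\theta^*+\varepsilon_k]$, and then
\[
|w(\theta_T)-\exp(-\mathcal N)|\le C\varepsilon_k,\qquad\sigma(2\theta_T)\le\varepsilon_k .
\]
Suppose also that $|o|\le\varepsilon_k$, and condition on everything except $G^1,G^2$. We have $\|\int g\,dG\|_{L^2}\le C|g|_\infty$. So, up to errors of $L^2$ norm $O(\varepsilon_k)$, the first integral in \eqref{Solved} is $\zeta^j$, and the second is
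\[
-w(\theta_T)\zeta^j+\int\varphi_2(t,\theta_T)\sigma(t-5)\,dB,
\]
where $B$ is the Brownian motion underlying $G^j$. The last integral has $L^2$ norm at most $C\sigma(2\theta_T)\le C\varepsilon_k$.

On $[-1,1]$ the map $\exp(\mathcal NA)$ is multiplication by $\exp(-\mathcal N)$. The event $|\zeta^1|,|\zeta^2|\le1/2$ has a fixed positive probability. By Chebyshev's inequality there are therefore $K$ and $c>0$, independent of $k$, such that $|y_T|\le K\varepsilon_k$ with conditional probability at least $c$.

Combining this with \eqref{Clock} and \eqref{Contract}, we find that the set
\[
\{|\tau-6-o_0|\le\varepsilon_k,\ |\theta|\le1,\ |a|\le1,\ |y|\le K\varepsilon_k\}
\]
has probability at least $c\varepsilon_k^2\exp(-C2^{2\alpha k})$ at time $T$. Its volume is $O(\varepsilon_k^3)$, and all these sets lie in one compact set. Since $\log(1/\varepsilon_k)\ge c2^{k\beta_0/\gamma}$ and $\beta_0/\gamma>2\alpha$, the ratio of probability to volume tends to infinity.
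\end{proof}

\end{document}
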